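\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{parskip,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pr}[1]{\mathbf{Pr}\left[#1\right]}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Geo}{\operatorname{Geo}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ho}{\widehat{\omega}}

\title{A coupled KPZ fixed point in multi-layer polynuclear growth}
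\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\normalsize
We find the joint multi-time scaling limit of two adjacent layers in stationary multi-layer polynuclear growth. The layers have independent profiles, decoupled fluxes and a common characteristic velocity, so hydrodynamics suggests two independent KPZ fixed points. The limit is instead a two-component Markov process, invariant under KPZ scaling, that no linear change of variables splits into independent parts. Its components run forwards and backwards through a single directed landscape, and its two-point function is a non-trivial Jordan block. If any fixed fraction of the weights passed between the layers is resampled, the invariant measures and fluxes stay the same but the layers become independent in the limit. These data therefore do not determine the universality class of a system with several conservation laws.
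\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{sec:intro}

Call a point $(x,t)\in\Z^2$ a \emph{vertex} if $x+t$ is even and a \emph{face} if $x+t$ is odd. Consider $N$ height functions $h_1,\ldots,h_N$ on the vertices. At each face $(x,t)$ with $t\geq 0$, the $k$-th of them grows by the rule
\begin{equation}\label{rule}
h_k(x,t+1)=\max\{h_k(x-1,t),\,h_k(x+1,t)\}+\omega_k(x,t),
\end{equation}
and produces the \emph{output weight}
\begin{equation}\label{output}
\ho_k(x,t)=\min\{h_k(x-1,t),\,h_k(x+1,t)\}-h_k(x,t-1).
\end{equation}
Write $\Geo(a)$ for the law that gives mass $(1-a)a^j$ to $j\geq 0$, and fix $0<q<1$. The weights $\omega_1$ are independent with law $\Geo(q)$. Every other layer is fed by the one above it. Independently at each face,
\begin{equation}\label{feed}
\omega_{k+1}(x,t)=
\begin{cases}
\ho_k(x,t) & \text{with probability } 1-\eps,\\
\text{a fresh } \Geo(q) \text{ variable} & \text{with probability } \eps.
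\end{cases}
\end{equation}
The top layer is discrete polynuclear growth (PNG). For $\eps=0$ the whole system is the multi-layer PNG dynamics of \cite{Jo, PS1}, in which islands that overlap in one layer nucleate in the next. For $\eps=1$ the layers are independent.

Johansson and Rahman \cite{JR} computed the multi-time distribution of the top layer, growing from a point, in the Kardar--Parisi--Zhang (KPZ) scaling limit. Liu \cite{Liu} solved the corresponding problem for TASEP. These laws are marginals of the KPZ fixed point \cite{MQR} and of the directed landscape \cite{DOV}, and they are expected to be universal for growth with one component. Here we ask for the multi-time law of several layers together, started from independent stationary profiles.

Along any space-like path the increments of different layers are exactly independent, whatever the value of $\eps$. A coupling between the layers can thus be seen only in time-like directions. Theorem \ref{thm:1} gives the scaling limit of two adjacent layers for $\eps=0$. Theorem \ref{thm:2} shows that this limit is coupled, already at the level of its two-point function. Theorem \ref{thm:3} shows that the layers decouple for every fixed $\eps>0$.

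\paragraph{\textbf{Interpretation as a system with several conservation laws}}
The slopes of the layers are $N$ locally conserved densities. For each vector of slopes $(s_1,\ldots,s_N)$ there is a product invariant measure, under which layer $k$ grows at the mean speed
\begin{equation}\label{flux}
j(s_k)=\frac{q+\sqrt{q+(1-q)^2s_k^2}}{1-q};
\end{equation}
see $\S$\ref{sec:flips}. Neither the measures nor the fluxes depend on $\eps$.

Nonlinear fluctuating hydrodynamics \cite{FSS, Sp} predicts the large scale fluctuations of such a system from its static covariance and the first two derivatives of its fluxes. When the characteristic velocities are distinct the modes are expected to decouple. For the two-point function of two-species exclusion this has been proved in \cite{ACH, FG}. When the velocities coincide, the modes travel together and new universality classes are expected. This case goes back to Erta\c{s} and Kardar \cite{EK}, and has been revived in connection with spin chains \cite{DGV}. The numerical studies \cite{RDKKS, SKP} find the dynamical exponent $3/2$, with scaling functions that depend on the Hessians of the fluxes. The one solvable case in \cite{RDKKS} is that in which a rotation makes each flux depend on its own density only. There the limit consists of independent KPZ fixed points.

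At slope zero our model has exactly these hydrodynamic data, and yet for $\eps=0$ it has a different limit. We know of no earlier scaling limit, for several KPZ modes with independent Brownian stationary profiles, that has been proved not to split into independent parts.

\paragraph{\textbf{Related work}}
The discrete input is Burke's theorem for last-passage percolation and the time reversal that comes with it \cite{CG, BCS}. Chains of stationary systems, each fed by the output of the previous one, are the multi-line processes of Ferrari and Martin \cite{FM}. Multi-path structures in the directed landscape are developed in \cite{DZ, DV2}. What we add is the joint time-like limit of the layers, the proof that it is coupled, and the contrast with $\eps>0$. Theorem \ref{thm:3} rests on the black noise theorem of Himwich and Parekh \cite{HP}. Related results on chaos and noise sensitivity are in \cite{GH, AHT, GGH}.

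\paragraph{\textbf{Additional remarks}}
The results have three limits. First, we do not treat fluxes that are coupled in every basis, which is the main open case in \cite{RDKKS}. Second, the new fixed point is unstable, by Theorem \ref{thm:3}. For $\eps=0$ a single noise field drives all layers, whereas \cite{RDKKS} assumes a non-degenerate noise matrix, so we do not contradict their expectations under that assumption. Third, for $N\geq3$ and $\eps=0$ we show that no limit point splits, but not that the limit point is unique. It would also be interesting to find a formula, in the spirit of \cite{JR}, for the scaling function $c$ of Theorem \ref{thm:2}.

\section{Statement of results} \label{sec:results}

\subsection{Notation and conventions} \label{sec:notation}

An \emph{edge} joins a vertex $(x,t)$ to $(x\pm1,t+1)$. The increment of a layer along it is $h_k(x\pm1,t+1)-h_k(x,t)$. The initial data are given on the rows $t=-1$ and $t=0$. Except in $\S$\ref{sec:flips}, we set $h_k(0,0)=0$ and take all increments between these two rows to be independent with law $\Geo(\sqrt q)$.

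\paragraph{\textbf{Scaling}}
We use the constants of \cite{JR},
\[
c_1=q^{-\frac16}(1+\sqrt q)^{\frac23},\qquad c_2=\frac{2\sqrt q}{1-\sqrt q},\qquad c_3=\frac{q^{\frac16}(1+\sqrt q)^{\frac13}}{1-\sqrt q}.
\]
For $x\in\R$ and $t\geq0$, let $[x,t]$ be the vertex in row $\lfloor 2tT\rfloor$ nearest to $2c_1xT^{2/3}$, with ties broken to the left. Put
\begin{equation}\label{scaling}
H^T_k(x,t)=\frac{h_k([x,t])-c_2tT}{c_3T^{1/3}}.
\end{equation}
Convergence of processes means convergence of finite dimensional distributions as $T\to\infty$. A \emph{limit point} is such a limit along a subsequence.

\paragraph{\textbf{Limiting objects}}
Brownian motions are two-sided, vanish at $0$ and have variance $2$ per unit length. The directed landscape is denoted $\LL(x,s;y,t)$, for $s<t$. If $f$ is a Brownian motion independent of $\LL$, then $\max_y\{f(y)+\LL(y,0;x,t)\}$ is the \emph{stationary KPZ fixed point}. Let $X$ be the maximizer for $(x,t)=(0,1)$. Its law $\rho$ is symmetric and has all moments.

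\begin{defn}\label{def:limit}
Let $f,g$ be Brownian motions and $\LL$ a directed landscape, all independent. Fix $\tau>0$. For $0\leq t\leq\tau$ set
\begin{align}
\fh_2(x,t)&=\max_y\,\{f(y)+\LL(y,0;x,t)\}, \label{forward}\\
\fh_1(x,t)&=b(0,0)-b(x,t),\qquad b(x,t)=\max_y\,\{\LL(x,t;y,\tau)+g(y)\}, \label{backward}
\end{align}
with the conventions $\fh_2(\cdot,0)=f$ and $b(\cdot,\tau)=g$.
\end{defn}

So $\fh_2$ grows forwards in time through $\LL$, while $-\fh_1$ grows backwards in time through the same $\LL$.

\paragraph{\textbf{Two-point function}}
For a process $(\fh_1,\ldots,\fh_N)$ and a smooth function $\phi$ of compact support, let $\fu_j(\phi,t)=-\int\phi'(x)\fh_j(x,t)\,dx$. This is the slope of $\fh_j$ tested against $\phi$. The two-point function is the matrix of distributions $S_{jk}(\cdot,t)$ defined by
\[
\E\big[\fu_j(\phi,t)\,\fu_k(\psi,0)\big]=\iint\phi(x)\psi(y)\,S_{jk}(x-y,t)\,dx\,dy .
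\]
We say that the process \emph{splits} if $\R^N=E\oplus E'$ for two non-zero subspaces such that the families $\{\sum_ka_k\fh_k:a\in E\}$ and $\{\sum_ka_k\fh_k:a\in E'\}$ are independent.

\subsection{The main theorems}

\begin{thm}\label{thm:1}
Suppose $\eps=0$ or, more generally, $\eps=o(T^{-1/3})$. For every $k<N$ and every $\tau$, the pair $(H^T_k,H^T_{k+1})$ converges on $\R\times[0,\tau]$ to $(\fh_1,\fh_2)$. These laws are consistent in $\tau$, and the resulting process on $\R\times[0,\infty)$ has the following properties.
\begin{enumerate}
\item Each component is a stationary KPZ fixed point.
\item The joint law of the increments is invariant under shifts of space and time. At each time $t$, the profiles $\fh_j(\cdot,t)-\fh_j(0,t)$, $j=1,2$, are independent Brownian motions.
\item For $\lambda>0$, the pair $\lambda^{-1}\fh_j(\lambda^2x,\lambda^3t)$, $j=1,2$, has the law of $(\fh_1,\fh_2)$.
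\item The process $t\mapsto(\fh_1(\cdot,t),\fh_2(\cdot,t))$ is Markov.
\end{enumerate}
\end{thm}

Let $J_j(x)=\fh_j(x,1)-\fh_j(x,0)$ be the integrated current of component $j$ at $x$, and define
\[
c(x)=\Cov\big(J_2(x),J_1(0)\big).
\]

\begin{thm}\label{thm:2}
The function $c$ is continuous and strictly positive, tends to $0$ at $\pm\infty$, and satisfies $\int c\leq2\,\E X^2$. The two-point function of $(\fh_1,\fh_2)$ is
\begin{equation}\label{jordan}
S(x,t)=t^{-\frac23}\begin{pmatrix}2\rho&0\\ c''&2\rho\end{pmatrix}\big(t^{-\frac23}x\big),\qquad c''\neq0,
\end{equation}
and it is the limit of the two-point function of $(H^T_k,H^T_{k+1})$ in the setting of Theorem \ref{thm:1}. The process $(\fh_1,\fh_2)$ does not split. More generally, for $\eps=0$ and any $N\geq2$, no limit point of $(H^T_1,\ldots,H^T_N)$ splits.
\end{thm}

\begin{thm}\label{thm:3}
For fixed $\eps\in(0,1]$ and any $N$, the process $(H_1^T,\ldots,H^T_N)$ converges to $N$ independent stationary KPZ fixed points.
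\end{thm}

\subsection{Discussion}

\paragraph{\textbf{Cross transport}}
The diagonal entry in \eqref{jordan} is the scaling function of Pr\"ahofer and Spohn \cite{PS2}. The off-diagonal entry has zero total mass, as the conservation law requires. Its second moment, taken with a smooth cutoff that is then removed, is $2t^{4/3}\int c>0$. So the cross diffusivity grows like $t^{1/3}$, at the same rate as the diagonal ones.

The rotated currents $(J_1\pm J_2)/\sqrt2$ have variances $\Var J_1\pm c(0)$. For independent components, as at the solvable point of \cite{RDKKS}, the two variances are equal. By Theorems \ref{thm:1} and \ref{thm:3}, a system with small $\eps$ shows the coupled behaviour at times $1\ll T\ll\eps^{-3}$ and loses it eventually.

\paragraph{\textbf{A continuum analogue}}
At positive temperature the case $\eps=0$ corresponds to the first two equations of O'Connell and Warren \cite{OW}. With $\xi$ a space-time white noise, they read formally
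\[
\partial_th_1=\tfrac12\partial_x^2h_1+\tfrac12(\partial_xh_1)^2+\xi,\qquad
\partial_th_2=\tfrac12\partial_x^2h_2+\partial_x^2h_1+\tfrac12(\partial_xh_2)^2+\xi .
\]
The components interact only through the viscosity and the noise, and power counting says that both terms vanish under KPZ scaling. Theorems \ref{thm:2} and \ref{thm:3} suggest that such terms can nevertheless decide the limit. We prove nothing about these equations here.

\section{Discrete considerations: the output weights} \label{sec:discrete}

\subsection{Flips and invariant measures} \label{sec:flips}

Fix a layer and a face $(x,t)$. Let $U$ and $V$ be the increments from $(x,t-1)$ to $(x+1,t)$ and to $(x-1,t)$. Let $U'$ and $V'$ be the increments from $(x-1,t)$ and from $(x+1,t)$ to $(x,t+1)$. By \eqref{rule} and \eqref{output},
\begin{equation}\label{flip}
U'=\omega+(U-V)_+,\qquad V'=\omega+(V-U)_+,\qquad \ho=\min\{U,V\}.
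\end{equation}
The edges between rows $-1$ and $0$ form a zigzag path. A \emph{flip} replaces a valley of the current path, with increments $(U,V)$, by the peak above it, with increments $(U',V')$. A \emph{space-like path} is one that is reached by finitely many flips, or by flipping whole rows.

Choose $\alpha_k,\beta_k\in(0,1)$ with $\alpha_k\beta_k=q$. In this subsection the initial increments are independent. In layer $k$ they have law $\Geo(\alpha_k)$ on edges of direction $(1,1)$ and law $\Geo(\beta_k)$ on edges of direction $(-1,1)$. The next lemma is the Burke property \cite{CG,BCS}.

\begin{lem}\label{lem:burke}
The following hold for every $\eps\in[0,1]$.
\begin{enumerate}
\item Each of the fields $\omega_k$ and $\ho_k$ consists of independent $\Geo(q)$ variables, and $\omega_k$ is independent of the initial data of the layers $k,\ldots,N$.
\item The increments of layer $k$ between rows $n$ and $n+1$ are independent of $(\ho_k(\cdot,t))_{t\leq n}$.
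\item Along any space-like path, the increments of all the layers are independent and have the same laws as initially.
\end{enumerate}
\end{lem}

\begin{proof}
The map $(U,V,\omega)\mapsto(U',V',\ho)$ is an involution of $\Z_{\geq0}^3$, and it preserves $U+\omega$ and $V+\omega$. If $\alpha\beta=q$ then $\alpha^U\beta^Vq^\omega=\alpha^{U+\omega}\beta^{V+\omega}$. So the map preserves $\Geo(\alpha)\otimes\Geo(\beta)\otimes\Geo(q)$.

Consider one layer with independent $\Geo(q)$ weights. By induction on flips, the increments on the current path, the outputs produced so far and the unused weights are all independent, with the stated laws. The same is true when a whole row is flipped, since those flips involve disjoint variables. This gives (1) and (2) for layer $1$. The operation \eqref{feed} preserves the law of the weights, so (1) and (2) follow for all layers by induction on $k$. For (3), perform each flip in the layers $1,\ldots,N$ in turn. At every stage the weight passed down is $\Geo(q)$ and independent of all current increments.
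\end{proof}

Let $a=\alpha/(1-\alpha)$ and $a'=\beta/(1-\beta)$ be the mean increments. The slope is $s=(a-a')/2$ and the speed is $j=(a+a')/2$. The relation $\alpha\beta=q$ becomes $(1-q)(j^2-s^2)=q(1+2j)$, which gives \eqref{flux}.

From now on $\alpha_k=\beta_k=\sqrt q$. Each row of each layer is then a symmetric random walk with steps distributed as $U-V$. The variance of $\Geo(\sqrt q)$ is $\sigma^2=\sqrt q/(1-\sqrt q)^2$, and $c_1\sigma^2=c_3^2$. Hence $H^T_k(\cdot,t)-H^T_k(0,t)$ converges to a Brownian motion, uniformly on compact sets.

\subsection{Forward and backward last passage}

Let $\omega$ be a field of weights, and let $u=(x,m)$ and $v=(y,n)$ be vertices with $m<n$. Define
\[
P_\omega(u,v)=\max_\pi\sum_{i=m+1}^{n}\omega(\pi_i,i-1),\qquad
\widehat P_\omega(u,v)=\max_\pi\sum_{i=m}^{n-1}\omega(\pi_i,i+1).
\]
The maxima are over paths with $\pi_m=x$, $\pi_n=y$ and steps $\pm1$, and are $-\infty$ if there is no such path. Equation \eqref{output} can be rewritten as
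\[
-h_k(x,t-1)=\max\{-h_k(x-1,t),\,-h_k(x+1,t)\}+\ho_k(x,t).
\]
This is the rule \eqref{rule} run backwards in time. Iterating the two rules gives
\begin{align}
h_k(v)&=\max_{u\text{ in row }0}\ \{h_k(u)+P_{\omega_k}(u,v)\}, \label{fw}\\
-h_k(u)&=\max_{v\text{ in row }n}\ \{\widehat P_{\ho_k}(u,v)-h_k(v)\}. \label{bw}
\end{align}
In each formula the row over which we maximize is independent of the weights that occur, by Lemma \ref{lem:burke}. For $\eps=0$ we have $\omega_{k+1}=\ho_k$. Thus layer $k$ read backwards and layer $k+1$ read forwards see the same weights.

Note that $\widehat P_\omega(u,v)$ differs from $P_\omega\big(u+(0,2),v+(0,2)\big)$ only by the weights at the two ends of the path.

\subsection{Two estimates}

The first estimate localizes the maximum in \eqref{fw}. Its proof is the exponential moment argument of \cite{Ra,EJS}. Let $\varphi(\kappa)=\log\E e^{\kappa U}$ for $U\sim\Geo(\sqrt q)$.

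\begin{lem}\label{lem:exit}
Let $h$ be a layer, with weights $\omega$. Let $v=(y,n)$ and $(y+r,0)$ be vertices with $0\leq r\leq n$. Put $R=\max_{x\geq y+r}\{h(x,0)+P_\omega((x,0),v)\}$. For $0<\kappa<-\log\sqrt q$,
\[
\log\E\, e^{\kappa(R-h(y+r,0))}\leq\frac n2\big(\varphi(\kappa)-\varphi(-\kappa)\big)-\frac r2\big(\varphi(\kappa)+\varphi(-\kappa)\big).
\]
\end{lem}

\begin{proof}
The variable $R-h(y+r,0)$ is independent of $h(y+r,0)-h(y-n,0)$, which is a sum of $(n+r)/2$ independent copies of $U-V$. The two variables add up to at most $h(v)-h(y-n,0)$. The segment from $(y-n,0)$ to $v$ lies on a space-like path, so this last difference is a sum of $n$ independent copies of $U$. Taking exponential moments gives
\[
\log\E\, e^{\kappa(R-h(y+r,0))}+\frac{n+r}2\big(\varphi(\kappa)+\varphi(-\kappa)\big)\leq n\varphi(\kappa). \qedhere
\]
\end{proof}

For the second estimate, let $\omega$ consist of independent $\Geo(q)$ weights. Let $\omega^\eps$ be obtained by resampling each of them with probability $\eps$. A square integrable function $F$ of $\omega$ has the orthogonal Efron--Stein decomposition $F=\sum_BF_B$, over finite sets $B$ of faces, and
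\begin{equation}\label{noiseop}
\E\big[F(\omega^\eps)\mid\omega\big]=\sum_B(1-\eps)^{|B|}F_B(\omega).
\end{equation}
The following is a standard stability bound; compare \cite{Ch,GH}.

\begin{lem}\label{lem:stable}
If $u$ and $v$ are joined by a path with $n$ steps, then $\E\big(P_\omega(u,v)-P_{\omega^\eps}(u,v)\big)^2\leq C\eps n$, where $C$ depends only on $q$.
\end{lem}

\begin{proof}
Let $F=P_\omega(u,v)$, and let $F^z$ be its value after the weight at the face $z$ is resampled. By \eqref{noiseop}, the left side equals
\[
2\sum_B\big(1-(1-\eps)^{|B|}\big)\|F_B\|_2^2\leq2\eps\sum_B|B|\,\|F_B\|_2^2=2\eps\sum_z\E(F-F^z)_+^2 .
\]
Given the other weights, $F=\max\{A,A'+\omega(z)\}$, where $A$ is the best value among paths that avoid $z$. Thus $(F-F^z)_+\leq(\omega(z)-\theta)_+$ with $\theta=(A-A')_+$. By the lack of memory of the geometric law, $\E(\omega(z)-\theta)_+^2\leq C\,\pr{\omega(z)>\theta}$. If $\omega(z)>\theta$ then every maximizing path uses $z$, and at most $n$ faces have this property.
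\end{proof}

\section{Asymptotics: the joint scaling limit} \label{sec:asymptotics}

\subsection{Results used about the directed landscape} \label{sec:inputs}

For a field $\omega$ of independent $\Geo(q)$ weights, put
\[
\LL^T_\omega(x,s;y,t)=\frac{P_\omega([x,s],[y,t])-c_2(t-s)T}{c_3T^{1/3}},
\]
and define $\widehat\LL^T_\omega$ in the same way from $\widehat P_\omega$. For an interval $I$, let $\cF_I$ be the $\sigma$-field generated by the values of $\LL$ with both times in $I$. Let $\cD_m$ be the partition of $[0,\tau]$ into $2^m$ equal intervals. We use the following known results.

\begin{itemize}
\item[(L1)] \cite{DOV} The landscape is continuous and invariant in law under translations. The $\cF_I$ are independent for intervals with disjoint interiors, and $\LL(x,r;z,t)=\max_y\{\LL(x,r;y,s)+\LL(y,s;z,t)\}$ for $r<s<t$. For fixed $s<t$ there is a random $C$, with all moments finite, such that for all $x,y$,
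\[
\Big|\LL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\leq C\log^2(2+|x|+|y|).
\]
\item[(L2)] \cite{DV} $\LL^T_\omega$ converges in law to $\LL$, uniformly on compact subsets of $\{s<t\}$.
\item[(L3)] \cite{HP} The restriction of $\LL$ to a bounded time interval is mixing under spatial shifts. Moreover, $\LL$ is a black noise. We use the latter in the following equivalent form (see \cite{Ts}): for every $Y\in L^2(\cF_{[0,\tau]})$,
\[
\lim_{m\to\infty}\sum_{I\in\cD_m}\Var\E[Y\mid\cF_I]=0 .
\]
\item[(L4)] \cite{Pi} The two-point function of the stationary KPZ fixed point at time $1$ is $2\rho$.
\end{itemize}

The largest weight in a box of side $O(T)$ is $O(\log T)$ with probability tending to one. By (L2) and the note after \eqref{bw}, it follows that $\widehat\LL^T_\omega-\LL^T_\omega\to0$ in probability, uniformly on compact sets.

\subsection{Convergence of one layer}

\begin{lem}\label{lem:local}
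Let $H^T$ be a rescaled layer with weights $\omega$, and let $f^T=H^T(\cdot,0)$. For $x\in\R$ and $t>0$,
\[
\lim_{K\to\infty}\limsup_{T\to\infty}\ \pr{H^T(x,t)\neq\max_{|y-x|\leq K}\{f^T(y)+\LL^T_\omega(y,0;x,t)\}}=0 .
\]
Consequently $(f^T,\LL^T_\omega,H^T)$ converges jointly to $(f,\LL,\fh)$, where $\fh$ is given by \eqref{forward}.
\end{lem}

\begin{proof}
Let $R^T$ be the maximum of the same expression over $y\geq x+K$. Apply Lemma \ref{lem:exit} with $\kappa=1/(c_3T^{1/3})$, $n=\lfloor2tT\rfloor$ and $r=2c_1KT^{2/3}+O(1)$. We have $\varphi(\kappa)=\frac12c_2\kappa+\frac12\sigma^2\kappa^2+O(\kappa^3)$ and $c_1\sigma^2=c_3^2$. Hence
\[
\limsup_{T\to\infty}\ \E\exp\{R^T-f^T(x+K)\}\leq e^{C-K},
\]
with $C$ depending only on $q$ and $t$. The variable $f^T(x+K)$ converges to a centred Gaussian of variance $2|x+K|$. So $\limsup_T\pr{R^T>-K/2}\to0$ as $K\to\infty$. By reflection, the same holds for the maximum over $y\leq x-K$.

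On the other hand, the term $y=x$ is tight by (L2). In view of \eqref{fw} this proves the first claim. The maximum over $|y-x|\leq K$ converges jointly with $(f^T,\LL^T_\omega)$, by (L2) and Donsker's theorem. By (L1), its limit equals the unrestricted maximum once $K$ is large. The second claim follows.
\end{proof}

The lemma uses only the joint law of the starting row and the weights. It therefore applies also to the backward evolution \eqref{bw}.

\subsection{Proof of Theorem \ref{thm:1}}

Fix $\tau$ and $k$, and let $n=\lfloor2\tau T\rfloor$. Set
\[
f^T=H^T_{k+1}(\cdot,0),\qquad g^T=H^T_k(0,\tau)-H^T_k(\cdot,\tau).
\]
By Lemma \ref{lem:burke}, the following three objects are independent: $f^T$, $g^T$, and the pair $(\ho_k,\omega_{k+1})$ restricted to the rows up to $n$. The first two converge to Brownian motions $f$ and $g$.

The field $\omega_{k+1}$ is the $\eps$-resampling of $\ho_k$. By Lemma \ref{lem:stable}, at any fixed point the difference $\LL^T_{\omega_{k+1}}-\LL^T_{\ho_k}$ has second moment $O(\eps T^{1/3})$, which tends to $0$. Both terms converge to continuous limits by (L2). Hence, for times in $[0,\tau]$,
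\[
\big(f^T,\ g^T,\ \LL^T_{\omega_{k+1}},\ \widehat\LL^T_{\ho_k}\big)\longrightarrow(f,g,\LL,\LL),
\]
with $f$, $g$ and $\LL$ independent.

Apply Lemma \ref{lem:local} to \eqref{fw} for layer $k+1$, and to \eqref{bw} for layer $k$. Jointly with the above, $H^T_{k+1}$ converges to $\fh_2$, and $H^T_k(0,\tau)-H^T_k(x,t)$ converges to $b(x,t)$. Since $H^T_k(0,0)=0$, the layer $H^T_k$ converges to $\fh_1$. The prelimit does not involve $\tau$, so the limits are consistent.

Property (1) is Lemma \ref{lem:local}, applied forwards to each layer. Property (2) is inherited from Lemma \ref{lem:burke}(3) and translation invariance. Rounding is harmless here, because moving a vertex by a bounded number of edges changes $H_k^T$ by $O(T^{-1/3})$ in probability. For property (3), take $\eps=0$ and note that $H_k^{\lambda^3T}(x,t)=\lambda^{-1}H_k^T(\lambda^2x,\lambda^3t)$.

For property (4), fix $0<t<\tau$. The $\sigma$-fields
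\[
\mathcal A=\sigma(f)\vee\cF_{[0,t]},\qquad \mathcal B=\sigma(g)\vee\cF_{[t,\tau]}
\]
are independent. The profile $w=\fh_1(\cdot,t)-\fh_1(0,t)=b(0,t)-b(\cdot,t)$ is $\mathcal B$-measurable. By the composition law in (L1), for $s<t$ we have
\[
b(x,s)-b(0,t)=\max_y\{\LL(x,s;y,t)-w(y)\}.
\]
So the history of both components up to time $t$ is measurable with respect to $\mathcal A\vee\sigma(w)$. For $s>t$ we have
\[
\fh_1(x,s)=\fh_1(0,t)+b(0,t)-b(x,s),\qquad \fh_2(x,s)=\max_y\{\fh_2(y,t)+\LL(y,t;x,s)\}.
\]
So the future is a function of the present state and of $\mathcal B$-measurable variables. The conditional law of the latter given $\mathcal A\vee\sigma(w)$ depends only on $w$, which is a function of the present state. This is the Markov property. \qed

\section{The two-point function} \label{sec:twopoint}

In this section $\tau=1$. By Definition \ref{def:limit},
\begin{equation}\label{currents}
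J_2(x)=\max_y\{f(y)-f(x)+\LL(y,0;x,1)\},\qquad J_1(x)=\max_y\{\LL(x,0;y,1)+g(y)-g(x)\}.
\end{equation}
Both currents are increasing functions of the same landscape, and this is the source of the correlation.

By (L1), the pair $(J_1,J_2)$ is stationary in $x$ and continuous in $L^2$. It is a function of $\LL$ and of the increments of $f$ and $g$, and it commutes with spatial shifts. These three inputs are independent and mixing, by (L3). Therefore $c$ and $d(x)=\Cov(J_2(x),J_2(0))$ are continuous and tend to $0$ at $\pm\infty$.

\subsection{Positivity}

\begin{prop}\label{prop:positive}
We have $c(x)>0$ for every $x\in\R$.
\end{prop}

\begin{proof}
Let $\gamma(f,g)$ be the conditional covariance of $J_2(x)$ and $J_1(0)$ given $(f,g)$. The conditional means of these two variables depend only on $f$ and only on $g$, respectively, so they are independent. Hence $c(x)=\E\,\gamma(f,g)$.

The values of $\LL^T_\omega$ are increasing functions of independent weights, so they are associated by Harris's inequality. Association is preserved by weak limits. Thus any finitely many values of $\LL$ are associated. For almost every $(f,g)$, each maximum in \eqref{currents} is an increasing limit of maxima over finite sets, and the convergence holds in $L^2$ by (L1). It follows that $\gamma(f,g)\geq0$ almost surely.

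It remains to find an event of positive probability on which $\gamma>0$. Let $A_n$ be the set of continuous functions $e$ such that
\[
e(y)\leq\tfrac1n\ \text{ for }|y|\leq\tfrac1n,\qquad e(y)\leq|y|-n\ \text{ for }|y|\geq\tfrac1n .
\]
A Brownian motion belongs to $A_n$ with positive probability. Put $Y=\LL(0,0;x,1)$. If $f\in A_n$, then $Y\leq J_2(x)+f(x)\leq Y_n$, where
\[
Y_n=\max\Big\{\tfrac1n+\max_{|y|\leq1/n}\LL(y,0;x,1),\ \ -n+\max_y\big(|y|+\LL(y,0;x,1)\big)\Big\}.
\]
The variable $Y_n$ does not depend on $f$, and $Y_n\to Y$ in $L^2$ by (L1). In the same way, if $g(x+\cdot)-g(x)\in A_n$, then $J_1(0)-g(x)$ lies between $Y$ and a variable that does not depend on $g$ and tends to $Y$ in $L^2$.

So on the event that both conditions hold, $\gamma(f,g)$ is uniformly close to $\Var Y$ when $n$ is large. This is the variance of the GUE Tracy--Widom law, which is positive.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

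\paragraph{\textbf{The entries of $S$}}
By Theorem \ref{thm:1}(3) it suffices to take $t=1$. The diagonal entries are given by (L4). The profile $\fh_2(\cdot,0)=f$ is independent of $\fh_1$, so $S_{12}=0$. For test functions $\phi$ and $\psi$,
\[
\int\phi'J_2=\fu_2(\phi,0)-\fu_2(\phi,1),\qquad\int\psi'J_1=\fu_1(\psi,0)-\fu_1(\psi,1).
\]
The covariance of the left sides is
\[
\iint\phi'(x)\psi'(y)\,c(x-y)\,dx\,dy=-\iint\phi(x)\psi(y)\,c''(x-y)\,dx\,dy .
\]
On the right, $\fu_2(\phi,0)$ is independent of $\fh_1$. Also $\fu_1(\psi,1)$ is a function of $g$, so it is independent of $\fh_2$. The covariance of the right sides is therefore $-\E[\fu_2(\phi,1)\fu_1(\psi,0)]$, and we conclude that $S_{21}(\cdot,1)=c''$. Since $c$ is positive and vanishes at infinity, it is not affine. Hence $c''\neq0$.

The spatial increments of $H^T_k$ at a fixed time are those of a rescaled random walk, so their fourth moments are locally bounded, uniformly in $T$. Convergence in law thus implies convergence of the two-point functions, as distributions.

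\paragraph{\textbf{Integrability of $c$}}
The same computation for $J_2$ alone gives $-d''=4\delta_0-4\rho$. As $d$ vanishes at infinity and $\rho$ is symmetric, $d(x)=4\,\E(X-|x|)_+$. In particular $\int d=2\,\E X^2$. The processes $J_1$ and $J_2$ have the same law, so the Cauchy--Schwarz inequality gives
\[
\int\Big(1-\frac{|x|}R\Big)_+c(x)\,dx=\frac1R\Cov\Big(\int_0^RJ_2,\int_0^RJ_1\Big)\leq\frac1R\Var\int_0^RJ_2\leq\int d .
\]
Now let $R\to\infty$ and use that $c>0$.

\paragraph{\textbf{No splitting}}
Let $\eps=0$ and $N\geq2$. Limit points exist by a diagonal argument, since each layer converges to a continuous process. Fix one of them, and choose $\phi,\psi$ with $\iint\phi(x)\psi(y)c''(x-y)\,dx\,dy\neq0$. Consider the $N\times N$ matrix
\[
M_{jk}=\E\big[\fu_j(\phi,1)\,\fu_k(\psi,0)\big].
\]
Layer $j$ is independent of the initial data of layer $k$ when $k>j$, so $M$ is lower triangular. By Theorem \ref{thm:1} and \eqref{jordan}, its diagonal entries are equal and its subdiagonal entries are non-zero. Hence $M$ is similar to a single Jordan block.

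Suppose that the limit point splits along $E\oplus E'$. At time $0$ its components are independent Brownian motions, so $E$ and $E'$ are orthogonal. Independence also gives $a^{\mathsf T}Ma'=a'^{\mathsf T}Ma=0$ for all $a\in E$ and $a'\in E'$. Thus $M$ maps both $E$ and $E'$ into themselves. This is impossible for a single Jordan block. The case $N=2$ is the assertion about $(\fh_1,\fh_2)$. \qed

\section{Decoupling under resampling} \label{sec:decouple}

Let $Y\in L^2(\cF_{[0,\tau]})$. The $\sigma$-fields $\cF_I$, $I\in\cD_m$, are independent and generate $\cF_{[0,\tau]}$. So $Y$ has an Efron--Stein decomposition $Y=\sum_{A\subset\cD_m}Y_A$. The next lemma is a standard consequence of blackness \cite{Ts}, and we include the proof.

\begin{lem}\label{lem:black}
For every $\ell\geq1$, the sum $\sum_{A\subset\cD_m,\ 1\leq|A|\leq\ell}\|Y_A\|_2^2$ tends to $0$ as $m\to\infty$.
\end{lem}

\begin{proof}
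The weights $\|Y_A\|_2^2$ are consistent under the map that sends a subset of $\cD_{m+1}$ to the set of its parents in $\cD_m$. They therefore define a finite measure $\mu$ on sequences $(A_m)$, along which $|A_m|$ is non-decreasing. The limit in question equals $\mu(1\leq\sup_m|A_m|\leq\ell)$. On this event there is a dyadic interval $I$ such that, for all large $m$, exactly one element of $A_m$ lies in $I$.

Fix $I$, and write $Y=\sum_iY^ie_i$. Here $Y^i\in L^2(\cF_I)$, and $(e_i)$ is an orthonormal basis for the functions of the landscape outside $I$. Then
\[
\mu(\text{exactly one element of }A_m\text{ lies in }I)=\sum_i\ \sum_{I'\in\cD_m,\ I'\subset I}\Var\E[Y^i\mid\cF_{I'}] .
\]
The inner sum is at most $\|Y^i\|_2^2$, and it tends to $0$ by (L3). So the right side tends to $0$ by dominated convergence. There are countably many $I$, and the lemma follows.
\end{proof}

\paragraph{\textbf{Proof of Theorem \ref{thm:3}}}
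By Lemma \ref{lem:local}, each layer converges to a stationary KPZ fixed point. It suffices to show, for each $k\geq2$, that layer $k$ is asymptotically independent of the layers above it.

Let $\Psi$ be a continuous function, bounded by $1$, of finitely many values of a process on $\R\times[0,\tau]$. Averaging over the initial profile, put
\[
F^T(\omega_k)=\E\big[\Psi(H^T_k)\mid\omega_k\big],\qquad Y=\E\big[\Psi(\fh)\mid\LL\big],
\]
where $\fh$ is given by \eqref{forward}. Let $\mathcal G$ be the $\sigma$-field generated by the first $k-1$ layers. The field $\ho_{k-1}$ is $\mathcal G$-measurable, and given $\mathcal G$ the field $\omega_k$ is its $\eps$-resampling. By \eqref{noiseop},
\begin{equation}\label{condvar}
\Var\E\big[\Psi(H^T_k)\mid\mathcal G\big]=\sum_{B\neq\emptyset}(1-\eps)^{2|B|}\,\|F^T_B\|_2^2 .
\end{equation}
We must show that this tends to $0$.

Group the rows of faces into $2^m$ slabs according to $\cD_m$. For $A\subset\cD_m$, let $W^T(A)$ be the sum of $\|F^T_B\|_2^2$ over the sets $B$ that meet exactly the slabs in $A$. We claim that
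\begin{equation}\label{slabs}
\lim_{T\to\infty}W^T(A)=\|Y_A\|_2^2 .
\end{equation}
To see this, take a second copy $\widetilde H^T$ of the layer. It uses the same weights in the slabs of $A$, independent weights in the other slabs, and an independent initial profile. Then
\[
\sum_{A'\subset A}W^T(A')=\E\big[\Psi(H^T_k)\,\Psi(\widetilde H^T)\big].
\]
In any joint limit of the two rescaled passage time fields, the two landscapes agree inside the slabs of $A$. Their restrictions to the interiors of different slabs, and to the same slab outside $A$, are independent. By continuity and the composition law, these restrictions determine both landscapes. By Lemma \ref{lem:local}, the expectation therefore converges to
\[
\Big\|\E\Big[Y\,\Big|\,\bigvee_{I\in A}\cF_I\Big]\Big\|_2^2=\sum_{A'\subset A}\|Y_{A'}\|_2^2 .
\]
Inclusion--exclusion now gives \eqref{slabs}.

A set $B$ that meets more than $\ell$ slabs has more than $\ell$ elements. So \eqref{condvar} and \eqref{slabs} imply
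\[
\limsup_{T\to\infty}\ \Var\E\big[\Psi(H^T_k)\mid\mathcal G\big]\leq\sum_{A\subset\cD_m,\ 1\leq|A|\leq\ell}\|Y_A\|_2^2+(1-\eps)^{2\ell}.
\]
Let $m\to\infty$, using Lemma \ref{lem:black}, and then let $\ell\to\infty$. This proves Theorem \ref{thm:3}. \qed

\end{document}
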